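# Stability of topological order without geometric locality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bravyi and Hastings proved that the gap of a topologically ordered commuting-projector Hamiltonian survives weak perturbations that decay exponentially in space, with a superpolynomially small ground-state splitting. Under the same hypotheses on the unperturbed Hamiltonian, we remove the assumption of spatial decay. It suffices that $\max_x\sum_{X\ni x}|X|^p\|V_X\|$ be small for a fixed exponent $p$, where the sets $X$ are arbitrary. The best earlier result of this kind required a Pauli stabilizer Hamiltonian and an exponential weight in place of $|X|^p$. We also prove an exponentially small splitting, both for few-body perturbations of arbitrary range and for the original Bravyi–Hastings class.

## 1. Introduction

Let $H_0=\sum_aQ_a$ be a sum of commuting projections, one for each cube of side 2 in $\mathbb Z_L^D$. Assume $P=\prod_a(1-Q_a)\neq0$. For a cube $\Gamma$, let $b_\ell(\Gamma)$ be its $\ell$-neighbourhood, and let $P(\Gamma)$ be the product of the $1-Q_a$ supported in $\Gamma$. Bravyi and Hastings [1] assume that there is a length $L^*$, with $L^\theta\le L^*<L$ for a fixed $\theta>0$, such that every operator $O$ on a cube $\Gamma$ of side at most $L^*$ satisfies:

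- **TQO-1.** $POP\in\mathbb CP$.
- **TQO-2.** If $OP=0$, then $OP(b_1(\Gamma))=0$.

Their perturbation $V$ is a sum of terms on cubes, the term on a cube of side $r$ having norm at most $Je^{-\mu r}$. For small $J$ they show that, up to a shift, the spectrum of $H_0+V$ lies in the union of the intervals
$$I_j=[\,j(1-b)-\delta,\ j(1+b)+\delta\,],\qquad j\in\operatorname{spec}H_0. \tag{1}$$
Here $b=O(J)$, and $\delta/J$ decays faster than any power of $L$.

### Best previous results

*General models.* Bravyi, Hastings and Michalakis [2] obtained a stretched-exponential $\delta$, and [1] remarks that its exponent can be taken close to 1. Michalakis and Zwolak [3] and Nachtergaele, Sims and Young [4] extended gap stability to frustration-free Hamiltonians. These theorems require rapid decay of the perturbation in the diameter of its terms. Their splitting bounds are weaker than exponential, and only polynomial for power-law interactions.

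*Pauli stabilizer models.* Klich [5] treated the toric code with a special class of perturbations. Lapa and Levin [6] treated Ising-type models with symmetric summable long-range interactions. Following Lavasani et al. [7], De Roeck et al. [8] proved stability of stabilizer codes under graph-local perturbations, with splitting exponentially small in the code distance. Yin and Lucas [9] proved this without geometric locality of the perturbation, assuming smallness of a norm of the form $\max_x\sum_{X\ni x}e^{\kappa|X|}\|V_X\|$. Both [8] and [9] use the Pauli structure. Both also need exponential decay in the *volume* $|X|$, so for $D\geq2$ they do not cover the perturbations of [1]. Recent discussions of the long-range problem are in [10].

### What is new

For every $H_0$ satisfying TQO-1 and TQO-2, including non-abelian models, we prove the following. The precise statement is Corollary 4.

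1. **A polynomial moment suffices.** The gap is stable when $\max_x\sum_{X\ni x}|X|^p\|V_X\|$ is small, whatever the shapes and diameters of the sets $X$. This class contains the perturbations of both [1] and [9]. To my knowledge the result is new even for the toric code.
2. **Few-body perturbations of any range give splitting $e^{-\Omega(L^*)}$.** This includes two-body couplings $|x-y|^{-\alpha}$ for every $\alpha>D$. It removes the stabilizer assumption from the long-range theorem of [9] on lattices.
3. **Under the hypotheses of [1], one can take $\delta=CJe^{-cL^*}$.** The exponential bound on the splitting persists along any gapped path $H_0+sV$, and does not need commutativity.

Section 8 shows that some moment condition is necessary, and that the range $\alpha>D$ and the exponential order of the splitting are optimal. Our value of $p$ is not claimed to be optimal. Our gap theorem needs a commuting $H_0$, so it does not replace [3, 4] for noncommuting models. It also does not cover every code treated in [8, 9].

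## 2. Setting and results

Let $\Lambda$ be a metric space with $N$ sites. Each site carries a Hilbert space of finite dimension at least 2. Let $H_0=\sum_aQ_a$, where the *checks* $Q_a$ are commuting orthogonal projections and $P=\prod_a(1-Q_a)\ne0$. The check $Q_a$ acts on a set $\Lambda_a$ of at most $w$ sites, and each site lies in at most $w$ of these sets.

Fix constants $K,m\ge1$ and a nondecreasing function $r\geq0$ such that, for every $k\geq1$, each ball of radius $r(k)$ has at most $Kk^m$ sites. For nonempty $X\subseteq\Lambda$ define
$$\partial X=\{a:\Lambda_a\cap X\neq\emptyset\},\qquad \hat X=\{a:\operatorname{dist}(\Lambda_a,X)\le r(|X|)\},$$
$$P_X=\prod_{a\in\partial X}(1-Q_a),\qquad \hat P_X=\prod_{a\in\hat X}(1-Q_a),\qquad \hat Q_X=1-\hat P_X .$$
Let $\mathcal B_X$ be the $*$-algebra generated by the operators on $X$ and the checks in $\partial X$. Our hypothesis, for a number $d>0$, is
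$$\hat P_XO\hat P_X\in\mathbb C\hat P_X\qquad\text{whenever } |X|\le d\text{ and }O\in\mathcal B_X. \tag{TQO}$$

**Theorem 1.** Assume (TQO). Let $V=\sum_XV_X$, where $V_X$ is Hermitian and acts on $X$. Suppose that one of the following holds:

- **(a)** $\max_x\sum_{X\ni x}|X|^p\|V_X\|\le J$, where $p\ge4m+8$.
- **(b)** $\max_x\sum_{X\ni x}e^{(\kappa_\infty+w+1)|X|}\|V_X\|\le J$, where $\kappa_\infty\geq0$.

There are $J_0,C>0$, depending only on $w,K,m$, and on $p$ in case (a), with the following property. If $J\le J_0$, there are a unitary $U$, a real $\zeta$ and Hermitian operators $W,\mathcal E$ such that
$$U(H_0+V)U^\dagger=\zeta+H_0+W+\mathcal E,\qquad \|W\phi\|\le b\|H_0\phi\|\ \text{ for all }\phi,\qquad\|\mathcal E\|\le\delta .$$
Here $b=CJ\le1/4$, and
$$\delta=CJN\,d^{-(p-1)/2}\ \text{ in case (a)},\qquad \delta=CJN\,e^{-\kappa_\infty d}\ \text{ in case (b)}.$$
The spectrum of $H_0+V-\zeta$ lies in the union of the intervals (1). An interval $I_j$ that is disjoint from the others contains exactly $\dim\ker(H_0-j)$ eigenvalues.

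The next theorem needs neither commutativity nor smallness.

**Theorem 2.** On $\mathbb Z_L^D$, let $H_0$ and $V$ be sums of Hermitian terms on cubes. On a cube of side $r$, let their terms have norms at most $J_1e^{-\mu r}$ and $Je^{-\mu r}$ respectively, with $J\le J_1$. Let $n_0$ be the ground-state degeneracy of $H_0$. Assume:

- The expectations of any projection on a cube of side at most $L^*$, in any two ground states of $H_0$, differ by at most $1/4$.
- For every $s\in[0,1]$, the lowest $n_0$ eigenvalues of $H_0+sV$ are separated from the others by at least $\gamma>0$.

Then the lowest $n_0$ eigenvalues of $H_0+V$ lie in an interval of length $CJL^De^{-cL^*}$. The constants $C,c>0$ depend only on $D,J_1,\mu,\gamma$.

**Proposition 3.**

1. TQO-1 and TQO-2 imply (TQO) with $w=2^D$, $K=15^D$, $m=D$ and $d=L^*/7$.
2. Consider a qubit stabilizer code with sparsity $w$ as above and distance at least $d_c$. Suppose each stabilizer of weight $k<d_c$ is a product of at most $K_0k$ generators, where $K_0\ge1$. Then (TQO) holds with $d=d_c/(2K_0w^3)$, and with $K,m$ depending only on $w,K_0$.

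The assumption in part 2 is the linear check soundness of [9], where it is verified for good quantum LDPC codes. Theorem 1(a) therefore applies to those codes too.

**Corollary 4.** Let $H_0$ satisfy TQO-1 and TQO-2.

1. Let $p\ge4D+8$ and $p>1+2D/\theta$. If $\max_x\sum_{X\ni x}|X|^p\|V_X\|\le J\le J_0(D,p)$, then (1) holds with $b=CJ$ and $\delta=CJL^D(L^*)^{-(p-1)/2}\to0$.
2. Suppose every $V_X$ acts on at most $k$ sites and $\max_x\sum_{X\ni x}\|V_X\|\le\varepsilon\le\varepsilon_0(D,k)$. For large $L$, the lowest $\operatorname{rank}P$ eigenvalues are separated from the rest by at least $1/2$. They lie in an interval of length $CL^D(C\varepsilon)^{L^*/(7k)}$, where $C=C(D,k)$.
3. For the perturbations of [1] with $J$ small, (1) holds with $b=CJ$ and $\delta=CJe^{-cL^*}$. The constants depend only on $D,\mu,\theta$.

### Method and credit

We use iterated Schrieffer–Wolff transformations, as in [2, 8, 9], and finish with a relative bound, as in [1]. Three ingredients extend this scheme.

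- A minimal projection in $\mathcal B_X$ replaces the Pauli structure (Lemma 6).
- Random sampling of the block-diagonal terms controls the linear error without a factor $|X|$ (Lemma 9).
- Large terms of $V$ enter only at late stages, as in the Moser–Zehnder treatment of finitely differentiable perturbations [11]. Lemma 10 moves them into the current frame at polynomial cost.

The sampling is inspired by randomized Hamiltonian simulation [12]. The norm used in case (b) is modelled on the syndrome-resolved norms of [8, 9].

## 3. Preliminaries

In Sections 3–5, $C$ denotes a constant with the dependence allowed in Theorem 1. Its value may change between lines. Put $\nu=2m+2$. Fix a unit ground state $\psi$ of $H_0$, and write $\omega(O)=\langle\psi,O\psi\rangle$.

Write $X\sim Y$ if $X\cap Y\ne\emptyset$ or some $\Lambda_a$ meets both sets. The following facts are immediate from the definitions.

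- $\mathcal B_X\mathcal B_Y\subseteq\mathcal B_{X\cup Y}$.
- $\mathcal B_X$ and $\mathcal B_Y$ commute unless $X\sim Y$.
- Every check outside $\partial X$ commutes with $\mathcal B_X$.
- For each $X$, there is a set of at most $w^2|X|$ sites that meets every $Y\sim X$.

### 3.1 Norms

In case (a), $\|\cdot\|_*$ denotes the usual norm of a vector or operator.

In case (b), for a set $s$ of checks let $\Pi_s=\prod_{a\in s}Q_a\prod_{a\notin s}(1-Q_a)$, and define
$$\|\phi\|_*=\sum_s\|\Pi_s\phi\|,\qquad \|O\|_*=\max\Big\{\max_s\sum_t\|\Pi_tO\Pi_s\|,\ \max_t\sum_s\|\Pi_tO\Pi_s\|\Big\}.$$
For $O\in\mathcal B_X$, the block $\Pi_tO\Pi_s$ vanishes unless $s$ and $t$ agree outside $\partial X$. Hence
$$\|O\|_*\le2^{w|X|}\|O\|\qquad(O\in\mathcal B_X).\tag{2}$$

In both cases $\|\cdot\|_*$ is submultiplicative and invariant under adjoints. It satisfies $\|O\phi\|_*\le\|O\|_*\|\phi\|_*$ and $\|\psi\|_*=1$. The Schur test gives $\|O\|\le\|O\|_*$. Equality holds if $O$ commutes with all checks.

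An *interaction* $F$ is an absolutely summable family of terms $F_i\in\mathcal B_{X_i}$, each with a nonempty *label* $X_i$. The same letter denotes the sum of the terms. We call $F$ Hermitian or anti-Hermitian if every term is. For $\kappa,j\ge0$ define
$$\|F\|_{\kappa,j}=\max_x\sum_{i:\,x\in X_i}|X_i|^je^{\kappa|X_i|}\|F_i\|_*,\qquad [F]_\kappa=\max_x\sum_{i:\,x\in X_i}e^{\kappa|X_i|}\|F_i\psi\|_* ,$$
and put $\|F\|_\kappa=\|F\|_{\kappa,0}$. Then $[F]_\kappa\le\|F\|_\kappa$. Merging terms with equal labels increases none of these quantities, and after merging we write $F=(F_X)$. For $\sigma,j>0$,
$$\|F\|_{\kappa,j}\le\Big(\frac{j}{e\sigma}\Big)^j\,\|F\|_{\kappa+\sigma}.\tag{3}$$

The *standard decomposition* of $\operatorname{ad}_FG=[F,G]$ has a term $[F_i,G_l]$, with label $X_i\cup Y_l$, for each pair of labels $X_i\sim Y_l$. The following estimate is well known; compare [13].

**Lemma 5.** For the standard decomposition,
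$$\|[F,G]\|_\kappa\le2w^2\big(\|F\|_{\kappa,1}\|G\|_\kappa+\|F\|_\kappa\|G\|_{\kappa,1}\big),\tag{4}$$
$$\frac1{l!}\|\operatorname{ad}_F^{\,l}G\|_\kappa\le\Big(\frac{4w^2\|F\|_{\kappa+\sigma}}\sigma\Big)^l\|G\|_{\kappa+\sigma}.\tag{5}$$

*Proof.* We have $\sum_{l:Y_l\sim X}e^{\kappa|Y_l|}\|G_l\|_*\le w^2|X|\,\|G\|_\kappa$, and likewise for $F$. A site of $X_i\cup Y_l$ lies in $X_i$ or in $Y_l$, which gives (4). By (3), the right side of (4) is at most $\frac{4w^2}{e\sigma}\|F\|_{\kappa+\sigma}\|G\|_{\kappa+\sigma}$. Apply this $l$ times with $\sigma/l$ in place of $\sigma$, and use $l!\ge(l/e)^l$. ∎

### 3.2 Splitting a term without enlarging its label

**Lemma 6.** If $|X|\le d$, there is a projection $E_X\in\mathcal B_X$ that commutes with all checks and satisfies $\hat P_X\le E_X\le P_X$. Moreover, for all $O\in\mathcal B_X$,
$$P_XOE_X=E_XOE_X=\omega(O)E_X,\qquad\|OE_X\|_*\le\|O\psi\|_* .$$

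*Proof.* The set $\{O\in\mathcal B_X:O\psi=0\}$ is a left ideal in a finite-dimensional $C^*$-algebra. It therefore equals $\mathcal B_X(1-E_X)$ for a projection $E_X\in\mathcal B_X$. Thus, for $O\in\mathcal B_X$, we have $O\psi=0$ if and only if $OE_X=0$.

In particular $Q_aE_X=0$ for $a\in\partial X$. So $E_X\le P_X$, and $E_X$ commutes with every check.

Taking the expectation in $\psi$ shows that the scalar in (TQO) is $\omega(O)$. Since $\omega(1-E_X)=0$, we get $\hat P_X(1-E_X)\hat P_X=0$. Hence $\hat P_X\le E_X$.

Checks outside $\partial X$ annihilate $O\psi$. Therefore $P_XO\psi=\hat P_XO\hat P_X\psi=\omega(O)\psi$, and so $P_XOE_X=\omega(O)E_X$. Multiplying by $E_X$ gives $E_XOE_X=\omega(O)E_X$. Applying this to $O^\dagger O$ gives $\|OE_X\|=\|O\psi\|$, which settles case (a).

For case (b), let $\pi_u=\prod_{a\in u}Q_a\prod_{a\in\partial X\setminus u}(1-Q_a)\in\mathcal B_X$ for $u\subseteq\partial X$. The block $\Pi_tOE_X\Pi_s$ vanishes unless $s=t\setminus\partial X$. In that case, with $u=t\cap\partial X$, its norm is at most
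$$\|\pi_uOE_X\|=\|\pi_uO\psi\|=\|\Pi_uO\psi\|.$$
So all row and column sums are at most $\|O\psi\|_*$. ∎

Call an interaction $T$ *raising* if $T_X=(1-P_X)T_XP_X$ for all $X$. Call $Z$ *null* if it is Hermitian and $Z_X\hat P_X=0$ for all $X$. A null term satisfies $Z_X=\hat Q_XZ_X\hat Q_X$ and $Z_X\psi=0$.

**Lemma 7.** Every Hermitian interaction can be written as $F=\zeta+T+T^\dagger+Z+F^{>}$, with $\zeta$ real, $T$ raising and $Z$ null, so that
$$\|T\|_\kappa\le[F]_\kappa,\qquad\|Z\|_\kappa\le2\|F\|_\kappa,\qquad\|F^>\|\le\frac{Ne^{-\kappa d}}{\max(1,d)}\|F\|_\kappa .$$

*Proof.* For $|X|\le d$ put
$$T_X=(1-E_X)F_XE_X,\qquad Z_X=(1-E_X)\big(F_X-\omega(F_X)\big)(1-E_X).$$
By Lemma 6, $F_X=\omega(F_X)+T_X+T_X^\dagger+Z_X$ and $T_X=(1-P_X)F_XE_X$. The same lemma gives the claimed properties of $T$ and $Z$. Let $F^>=\sum_{|X|>d}F_X$. Its bound follows from
$$\|F^>\|\le\sum_x\ \sum_{X\ni x,\,|X|>d}\frac{\|F_X\|}{|X|}.\qquad∎$$

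For a raising $T$, let $H_X=\sum_{a\in\partial X}Q_a$, and let $H_X^{-1}\in\mathcal B_X$ be its pseudoinverse. Define the *generator* $A$ of $T$ by
$$B_X=H_X^{-1}T_X,\qquad A_X=B_X-B_X^\dagger .$$
We have $\|H_X^{-1}\|_*\le1$, $B_X^\dagger\psi=0$ and $[H_0,B_X]=[H_X,B_X]=T_X$. Consequently
$$[A,H_0]=-(T+T^\dagger),\qquad\|A_X\|_*\le2\|T_X\|_*,\qquad H_0A_X\psi=T_X\psi.\tag{6}$$

### 3.3 The relative bound

For any numbers $c_Y\ge0$,
$$\max_a\sum_{Y:\,a\in\hat Y}|\hat Y|\,c_Y\le C\max_x\sum_{Y\ni x}|Y|^\nu c_Y.\tag{7}$$
To see this, note that $|\hat Y|\le wK|Y|^{m+1}$. If $a\in\hat Y$ and $2^j\le|Y|<2^{j+1}$, then $Y$ meets the $r(2^{j+1})$-neighbourhood of $\Lambda_a$. That neighbourhood has at most $wK2^{(j+1)m}$ sites. These $Y$ therefore contribute at most $C2^{j(2m+1-\nu)}=C2^{-j}$ times the maximum on the right. Summing over $j$ proves (7).

**Lemma 8.** If $W$ is null, then $\|W\phi\|\le C\|W\|_{0,\nu}\|H_0\phi\|$ for every $\phi$.

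*Proof.* Let $c_Y=\|W_Y\|$, let $\beta$ be the left side of (7), and write $\langle O\rangle=\langle\phi,O\phi\rangle$. Expand $\|W\phi\|^2=\sum_{Y,Y'}\langle W_YW_{Y'}\rangle$. We use $\hat Q_Y\le\sum_{a\in\hat Y}Q_a$.

If $\hat Y\cap\hat Y'=\emptyset$, then $\hat Q_Y$ commutes with $W_{Y'}$ and $\hat Q_{Y'}$ commutes with $W_Y$. Hence $|\langle W_YW_{Y'}\rangle|\le c_Yc_{Y'}\langle\hat Q_Y\hat Q_{Y'}\rangle$. The operator $\sum_Yc_Y\hat Q_Y$ commutes with $H_0$ and lies between $0$ and $\beta H_0$. So these pairs contribute at most $\beta^2\langle H_0^2\rangle$.

For the other pairs use $|\langle W_YW_{Y'}\rangle|\le\frac12c_Yc_{Y'}\langle\hat Q_Y+\hat Q_{Y'}\rangle$. They contribute at most
$$\beta\sum_Y|\hat Y|c_Y\langle\hat Q_Y\rangle\le\beta^2\langle H_0\rangle\le\beta^2\langle H_0^2\rangle .$$
Thus $\|W\phi\|\le\sqrt2\,\beta\|H_0\phi\|$, and (7) finishes the proof. ∎

## 4. The two main estimates

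Put $\kappa_\infty=0$ in case (a). In both cases let
$$\kappa_n=\kappa_\infty+2^{-n}.$$

### 4.1 The linear error

**Lemma 9.** Let $T$ be raising with generator $A$. Let $W$ be null with $\|W\|_{\kappa_{n+1},\nu}\le\eta$. Then the operator $[A,W]$ is the sum of a Hermitian interaction $F$ with
$$[F]_{\kappa_{n+1}}\le C\eta\|T\|_{\kappa_n},\qquad\|F\|_{\kappa_{n+1}}\le C2^n\eta\|T\|_{\kappa_n}.$$

The absence of a factor $2^n$ in the first bound is what makes the iteration converge.

*Proof.* Write $\kappa=\kappa_{n+1}$ and $\phi_X=A_X\psi$. By (6) and $W_Y\psi=0$,
$$[A_X,W_Y]\psi=-W_Y\phi_X,\qquad\|\phi_X\|_*\le2\|T_X\|_*,\qquad\|H_0\phi_X\|_*\le\|T_X\|_* .$$

**Case (b).** Use the standard decomposition. The second bound follows from (3) and (4).

For the first bound, note that $\sum_a\|Q_a\phi\|_*=\sum_s|s|\,\|\Pi_s\phi\|=\|H_0\phi\|_*$. Since $W_Y=W_Y\hat Q_Y$, (7) gives
$$\sum_Ye^{\kappa|Y|}\|W_Y\phi_X\|_*\le\sum_Ye^{\kappa|Y|}\|W_Y\|_*\sum_{a\in\hat Y}\|Q_a\phi_X\|_*\le C\eta\|T_X\|_* .$$
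Fix a site $z$. By this inequality, the pairs with $z\in X$ contribute at most $C\eta\|T\|_\kappa$. The pairs with $z\in Y$ contribute at most
$$\sum_{Y\ni z}e^{\kappa|Y|}\|W_Y\|_*\cdot2w^2|Y|\,\|T\|_\kappa\le2w^2\eta\|T\|_\kappa .$$

**Case (a).** Now $\kappa_n=2\kappa$. Discard the zero terms of $W$, and set
$$\lambda_Y=\frac{\|W_Y\|}{2w^2\eta}\le\frac12,\qquad\overline W_Y=\frac{W_Y}{\lambda_Y},\qquad\text{so that }\ \|\overline W_Y\|=2w^2\eta .$$
Let $\xi_Y\in\{0,1\}$ be independent random variables with means $\lambda_Y$. Define
$$W^{\xi,X}=\sum_{Y\sim X}\xi_Y\overline W_Y,\qquad X^\xi=X\cup\bigcup_{Y\sim X,\ \xi_Y=1}Y .$$
Then $[A_X,W]=\mathbb E\,[A_X,W^{\xi,X}]$. Let $F$ have the term $\Pr(\xi)\,[A_X,W^{\xi,X}]$, with label $X^\xi$, for each pair $(X,\xi)$.

*Step 1: absorbing the weight.* Let $\tilde{\mathbb E}$ denote expectation when the $\xi_Y$ are independent with means
$$\tilde\lambda_Y=\frac{\lambda_Ye^{\kappa|Y|}}{1+\lambda_Y(e^{\kappa|Y|}-1)}\le\lambda_Ye^{\kappa|Y|}.$$
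The hypothesis on $W$ gives
$$\max_x\sum_{Y\ni x}|Y|^\nu\tilde\lambda_Y\le\max_x\sum_{Y\ni x}|Y|^\nu\lambda_Ye^{\kappa|Y|}\le\frac1{2w^2}.\tag{8}$$
Since $e^u-1\le ue^u$, it follows that $\prod_{Y\sim X}\big(1+\lambda_Y(e^{\kappa|Y|}-1)\big)\le e^{\kappa|X|/2}$. Also $|X^\xi|\le|X|+\sum_{Y\sim X}\xi_Y|Y|$. So every function $f\ge0$ of $(\xi_Y)_{Y\sim X}$ satisfies
$$\mathbb E\big(e^{\kappa|X^\xi|}f\big)\le e^{3\kappa|X|/2}\,\tilde{\mathbb E}f.\tag{9}$$

*Step 2: a second-moment bound.* For any family $\mathcal Y$ of labels, independence gives
$$\tilde{\mathbb E}\Big\|\sum_{Y\in\mathcal Y}\xi_Y\overline W_Y\phi_X\Big\|^2\le\Big\|\sum_{Y\in\mathcal Y}\tilde\lambda_Y\overline W_Y\phi_X\Big\|^2+\sum_{Y\in\mathcal Y}\tilde\lambda_Y\|\overline W_Y\phi_X\|^2 .$$
By Lemma 8 and (8), the first term is at most $C\eta^2\|H_0\phi_X\|^2$. By (7) and (8), the second is at most
$$C\eta^2\sum_Y\tilde\lambda_Y\langle\phi_X,\hat Q_Y\phi_X\rangle\le C\eta^2\langle\phi_X,H_0\phi_X\rangle\le C\eta^2\|H_0\phi_X\|^2 .$$
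Moreover, $\tilde{\mathbb E}\sum_{Y\sim X}\xi_Y\le|X|/2$ by (8). Therefore
$$\tilde{\mathbb E}\,\big\|[A_X,W^{\xi,X}]\psi\big\|\le C\eta\|T_X\|,\qquad\tilde{\mathbb E}\,\big\|[A_X,W^{\xi,X}]\big\|\le C\eta|X|\,\|T_X\|.\tag{10}$$
Both bounds remain true, with a larger $C$, after conditioning on one event $\xi_Y=1$. Indeed, the single term $[A_X,\overline W_Y]$ has norm at most $C\eta\|T_X\|$, and the argument above applies to the remaining labels.

*Step 3: summing at a site.* For each site $z$,
$$\mathbf 1[z\in X^\xi]\le\mathbf 1[z\in X]+\sum_{Y\ni z,\ Y\sim X}\xi_Y .$$
Using (9), (10) and then (8), we obtain
$$[F]_\kappa\le C\eta\max_z\sum_Xe^{3\kappa|X|/2}\|T_X\|\Big(\mathbf 1[z\in X]+\sum_{Y\ni z,\ Y\sim X}\tilde\lambda_Y\Big)\le C\eta\|T\|_{3\kappa/2}.$$
The same computation with the second bound in (10) gives $\|F\|_\kappa\le C\eta\|T\|_{3\kappa/2,\,1}$. Since $\kappa_n-3\kappa/2=2^{-n-2}$, (3) completes the proof. ∎

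### 4.2 Conjugating a large term

A direct commutator expansion of $UV_XU^\dagger$ costs a factor exponential in $|X|$. The next lemma reduces the cost to $|X|$, by allowing labels of size about $|X|^2$.

**Lemma 10.** In case (a), let $A_0,\dots,A_{n-1}$ be anti-Hermitian interactions with $\sum_j4^j\|A_j\|_{\kappa_j}\le1/(32w^2)$. Put $U_n=e^{A_{n-1}}\cdots e^{A_0}$. Let $V'=\sum_XV_X$, where each $V_X$ is Hermitian, acts on $X$, and has $|X|^2\le2^n$. Then $U_nV'U_n^\dagger$ is the sum of a Hermitian interaction $F$ with $\|F\|_{\kappa_n}\le C\|V'\|_{0,1}$.

*Proof.* We express the conjugation through conjugated swaps, a device from [14].

*Step 1: single-site swaps.* Attach an ancilla copy to each site. Lemma 5 holds, with the same proof, when $\mathcal B_Y$ is tensored with all operators on the ancillas of $Y$. Let $\mathsf S_x$ swap $x$ with its ancilla, and put $h_x=\frac\pi2(1-\mathsf S_x)$. Then $h_x$ has spectrum $\{0,\pi\}$, and $e^{ih_x}=\mathsf S_x$.

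Use (5) and then (3), each with $\sigma=2^{-j-2}$. For any interaction $G$ this gives
$$\|e^{\operatorname{ad}A_j}G\|_{\kappa_{j+1},1}\le\big(1+C4^j\|A_j\|_{\kappa_j}\big)\|G\|_{\kappa_j,1}.$$
Apply this successively, starting from $(h_x)_{x\in\Lambda}$ and keeping terms that come from different $x$ separate. We get $U_nh_xU_n^\dagger=\sum_{Y\ni x}h_{x,Y}$, where the $h_{x,Y}$ are Hermitian and
$$\max_z\sum_x\sum_{Y\ni z}|Y|e^{\kappa_n|Y|}\|h_{x,Y}\|\le C.\tag{11}$$
Taking $z=x$ shows that $\sum_Y|Y|e^{\kappa_n|Y|}\|h_{x,Y}\|\le C$ for each $x$.

*Step 2: the swap of a set.* For an interaction $G$ with terms $G_j$ and labels $Y_j$, define
$$M(G)=\sum_je^{\kappa_n|Y_j|}\|G_j\|,\qquad M_z(G)=\sum_{j:\,z\in Y_j}e^{\kappa_n|Y_j|}\|G_j\| .$$
Expand products termwise and label them by unions. Then $M$ is submultiplicative, and
$$M_z(GG')\le M_z(G)M(G')+M(G)M_z(G').$$

Fix a term $V_X$, and let $k=|X|$, so that $\kappa_n\le k^{-2}$. Let $G$ consist of the nonzero $h_{x,Y}$ with $x\in X$, and put $g=\sum_j\|G_j\|$. By Step 1 and $e^u-1\le ue^u$,
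$$\pi k=\|G\|\le g\le M(G)\le Ck,\qquad M(G)-g\le C\kappa_nk .$$
Hence $M(G)/g\le1+Ck^{-2}$.

Put $\tau=k^{-2}$. Following Wan, Berta and Campbell [12], distribute the identity among the first-order terms of the exponential:
$$e^{i\tau G}=\sum_j\frac{\|G_j\|}g\Big(1+i\tau g\frac{G_j}{\|G_j\|}\Big)+\sum_{l\ge2}\frac{(i\tau G)^l}{l!}.$$
Give the $j$th term of the first sum the label $Y_j$. Because $G_j$ is Hermitian, the bracket has norm $\sqrt{1+\tau^2g^2}\le1+Ck^{-2}$. Also $\tau M(G)\le C/k$. This decomposition therefore satisfies
$$M(e^{i\tau G})\le1+Ck^{-2},\qquad M_z(e^{i\tau G})\le Ck^{-1}M_z(G).\tag{12}$$

*Step 3: removing the ancillas.* Let $V_X^{\rm anc}$ be the copy of $V_X$ on the ancillas. It commutes with $U_n$. Since $e^{iG}=U_n\big(\prod_{x\in X}\mathsf S_x\big)U_n^\dagger$,
$$U_nV_XU_n^\dagger\otimes1=(e^{i\tau G})^{k^2}\,V_X^{\rm anc}\,(e^{i\tau G})^{k^2}.$$
Expand the $2k^2$ exponentials as in Step 2. In each product, take the normalized partial trace over all ancillas, and then the Hermitian part. Neither operation increases the norm. The result lies in $\mathcal B_Y$, where $Y$ is the union of the $2k^2$ labels.

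By (12), we have decomposed $U_nV_XU_n^\dagger$ with
$$M_z\le2k^2\,(1+Ck^{-2})^{2k^2}\,Ck^{-1}M_z(G)\|V_X\|\le C|X|\,\|V_X\|\sum_{x\in X}\sum_{Y\ni z}e^{\kappa_n|Y|}\|h_{x,Y}\| .$$
Sum over $X$, exchange the sums over $X$ and $x$, and use (11). ∎

## 5. Proof of Theorem 1

**The pieces of $V$.** In case (a), put $q=(p-1)/2$. For $n\geq0$, let $V^{(n)}$ consist of the terms with $2^{n-1}<|X|^2\le2^n$. Then $\|V^{(n)}\|_{0,1}\le2^qJ\,2^{-qn}$.

In case (b), put $q=\nu+3/2$, $V^{(0)}=V$, and $V^{(n)}=0$ for $n\ge1$. By (2), $\|V\|_{\kappa_0}\le J$.

In both cases $q\ge\nu+3/2$. There is also a constant $C_1$ with the following property. Whenever $A_0,\dots,A_{n-1}$ satisfy the smallness condition of Lemma 10, the operator $U_nV^{(n)}U_n^\dagger$ has a Hermitian decomposition with
$$\|U_nV^{(n)}U_n^\dagger\|_{\kappa_n}\le\tfrac12\epsilon_n,\qquad\text{where }\ \epsilon_n:=C_1J\,2^{-qn}.\tag{13}$$
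In case (a) this is Lemma 10, and in case (b) it is immediate. We choose $J_0$ so that $\epsilon_0$ is small.

**The induction.** We construct $U_n=e^{A_{n-1}}\cdots e^{A_0}$, null interactions $Z_j$ and Hermitian interactions $R_n$ such that
$$U_n\Big(H_0+\sum_{j\le n}V^{(j)}\Big)U_n^\dagger=\zeta_n+H_0+\sum_{j<n}Z_j+R_n+\mathcal E_n,\tag{14}$$
$$[R_n]_{\kappa_n}\le\epsilon_n,\qquad\|R_n\|_{\kappa_n}\le2^n\epsilon_n.\tag{15}$$
Start with $U_0=1$, $R_0=V^{(0)}$, $\zeta_0=0$ and $\mathcal E_0=0$.

Suppose the construction has reached stage $n$. Lemma 7 gives $R_n=\zeta_n'+S_n+Z_n+R_n^>$, where $S_n=T_n+T_n^\dagger$. Let $A_n$ be the generator of $T_n$. Then
$$\|T_n\|_{\kappa_n}\le\epsilon_n,\qquad\|S_n\|_{\kappa_n},\ \|A_n\|_{\kappa_n}\le2\epsilon_n,\qquad\|Z_n\|_{\kappa_n}\le2^{n+1}\epsilon_n .$$
In particular $\sum_{j\le n}4^j\|A_j\|_{\kappa_j}\le4\epsilon_0$, so (13) is available at stage $n+1$.

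Put $W_n=\sum_{j\le n}Z_j$. For $j\le n$ we have $\kappa_j-\kappa_{n+1}\ge2^{-j-1}$. By (3) and $q\ge\nu+3/2$,
$$\|W_n\|_{\kappa_n}+\|W_n\|_{\kappa_{n+1},\nu}\le C\sum_{j\le n}2^{(\nu+1)j}\epsilon_j\le C\epsilon_0.\tag{16}$$

Since $[A_n,H_0]=-S_n$,
$$e^{A_n}(H_0+W_n+S_n)e^{-A_n}=H_0+W_n+[A_n,W_n]+R_n',$$
where
$$R_n'=\sum_{l\ge2}\frac{\operatorname{ad}_{A_n}^{\,l}W_n}{l!}+\sum_{l\ge1}\frac l{l+1}\,\frac{\operatorname{ad}_{A_n}^{\,l}S_n}{l!}.$$
Apply (5) with $\sigma=2^{-n-1}$. Since $4^n\epsilon_n\le\epsilon_0$ is small,
$$\|R_n'\|_{\kappa_{n+1}}\le C(2^n\epsilon_n)^2\epsilon_0+C2^n\epsilon_n^2\le C\epsilon_0\epsilon_n .$$

Decompose $[A_n,W_n]$ by Lemma 9, with $\eta=C\epsilon_0$ from (16). Define
$$R_{n+1}=[A_n,W_n]+R_n'+U_{n+1}V^{(n+1)}U_{n+1}^\dagger,$$
$$\mathcal E_{n+1}=e^{A_n}(\mathcal E_n+R_n^>)e^{-A_n},\qquad\zeta_{n+1}=\zeta_n+\zeta_n' .$$
Then (14) holds at stage $n+1$, and
$$[R_{n+1}]_{\kappa_{n+1}}\le C\epsilon_0\epsilon_n+\tfrac12\epsilon_{n+1},\qquad\|R_{n+1}\|_{\kappa_{n+1}}\le C2^n\epsilon_0\epsilon_n+\tfrac12\epsilon_{n+1}.$$
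The constant $C$ does not depend on $n$ or $\kappa_\infty$. If $C\epsilon_0\le2^{-q-1}$, then (15) holds at stage $n+1$.

**The limit.** Every interaction satisfies $\|F\|\le N\|F\|_0$. So, for the fixed finite system, the operators $A_n$, $R_n$, $S_n$, $Z_n$, $R_n^>$ and the numbers $\zeta_n'$ are absolutely summable. Letting $n\to\infty$ in (14) gives
$$U(H_0+V)U^\dagger=\zeta+H_0+W+\mathcal E,\qquad W=\sum_jZ_j .$$
By (16) and Lemma 8, $\|W\phi\|\le CJ\|H_0\phi\|$. By Lemma 7,
$$\|\mathcal E\|\le\sum_n\|R_n^>\|\le\frac{C_1JNe^{-\kappa_\infty d}}{\max(1,d)}\sum_{n\ge0}2^{-(q-1)n}e^{-2^{-n}d}.$$
In case (b), bound the last sum by a constant. In case (a), bound it by $Cd^{-(q-1)}$, using that $\sum_{n\in\mathbb Z}(2^{-n}d)^{q-1}e^{-2^{-n}d}$ is bounded uniformly in $d>0$. This gives the stated values of $\delta$.

**The spectrum.** We argue as in [1]. If $(H_0+W)\phi=\lambda\phi$ with $\phi\neq0$, then
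$$\big\langle\phi,\big((H_0-\lambda)^2-b^2H_0^2\big)\phi\big\rangle\le0 .$$
So $|\lambda-j|\le bj$ for some $j\in\operatorname{spec}H_0$. Adding $\mathcal E$ moves each eigenvalue by at most $\delta$. The same inclusion holds for $H_0+s(W+\mathcal E)$ with $0\le s\le1$, so continuity gives the multiplicities. ∎

## 6. Proof of Theorem 2

We show that a gap upgrades constant-error indistinguishability to exponentially accurate indistinguishability. Write $H_s=H_0+sV$, and let $P_s$ project onto its lowest $n_0$ eigenvalues.

We use two standard results. Let $O$ act on a cube $\Gamma$ of side $r$. Let $\mathbb E_\ell$ be the normalized partial trace over the complement of $b_\ell(\Gamma)$, viewed as a unital positive map.

- **Lieb–Robinson bound** [15]. There are $C,v,\mu'>0$ such that
$$\|(\mathrm{id}-\mathbb E_\ell)(e^{itH_s}Oe^{-itH_s})\|\le Cr^De^{v|t|-\mu'\ell}\|O\| .$$
- **Quasi-adiabatic continuation** [16]. There are unitaries $U_s$ with $P_s=U_sP_0U_s^\dagger$, and a function $f$ decaying faster than any power, such that
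$$\|(\mathrm{id}-\mathbb E_\ell)(U_s^\dagger OU_s)\|\le r^Df(\ell)\|O\| .$$

The constants and $f$ depend only on $D,J_1,\mu,\gamma$. We may assume that $L^*$ is large, because the width is always at most $2\|V\|\le CJL^D$.

*Step 1: constant error.* Let $\Theta$ be a projection on a cube of side at most $L^*/2$. By quasi-adiabatic continuation, $U_s^\dagger\Theta U_s$ is within $1/8$ of an operator $0\le\Theta'\le1$ on a cube of side at most $L^*$. This $\Theta'$ is a convex combination of projections on that cube. Hence, for unit vectors $\phi,\phi'$ in the range of $P_s$,
$$|\langle\phi,\Theta\phi\rangle-\langle\phi',\Theta\phi'\rangle|\le\tfrac14+\tfrac28=\tfrac12.\tag{17}$$

*Step 2: filtering.* Let $O$ be Hermitian, of norm at most 1, and supported on a cube of side at most $L^*/4$. Let $\rho$ be the centred Gaussian density of variance $L^*$. As in [15, 16], consider
$$\tilde O=\int\rho(t)\,e^{itH_s}Oe^{-itH_s}\,dt .$$
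The operators $O$ and $\tilde O$ have the same expectation in every eigenvector of $H_s$.

In the integral for $(1-P_s)\tilde OP_s$, shift the contour to $t+iy$ with $y=\gamma L^*$. By the gap, the operator factor then has norm at most $e^{-\gamma y}$. Also $|\rho(t+iy)|=\rho(t)e^{y^2/(2L^*)}$. Thus
$$\|(1-P_s)\tilde OP_s\|\le e^{-\gamma^2L^*/2}.$$

Put $\ell=\lfloor L^*/8\rfloor$ and $O'=\mathbb E_\ell\tilde O$. Then $O'$ is Hermitian and acts on a cube of side at most $L^*/2$. Use the Lieb–Robinson bound for $|t|\le\mu'\ell/(2v)$, and the Gaussian tail for larger $|t|$. This gives $\|O'-\tilde O\|\le Ce^{-cL^*}$.

*Step 3: amplification.* Let $u_-\le u_+$ be the extreme eigenvalues of $P_s\tilde OP_s$ on the range of $P_s$, with unit eigenvectors $\phi_\pm$. By Step 2,
$$\|(O'-u_\pm)\phi_\pm\|\le\sigma:=Ce^{-cL^*}.$$
Suppose $u_+>u_-$. Let $\Theta$ be the spectral projection of $O'$ onto values above $(u_++u_-)/2$. Chebyshev's inequality gives
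$$\langle\phi_+,\Theta\phi_+\rangle-\langle\phi_-,\Theta\phi_-\rangle\ge1-\frac{8\sigma^2}{(u_+-u_-)^2}.$$
Comparing with (17) gives $u_+-u_-\le4\sigma$. So the expectations of $O$ in any two eigenvectors of $H_s$ in the range of $P_s$ differ by at most $4\sigma$.

*Step 4: the energies.* By Rellich's theorem, the eigenvalues $\lambda_i(s)$ and orthonormal eigenvectors $\psi_i(s)$ of $H_s$ can be chosen analytic in $s$. By the gap, the $n_0$ branches that start at the ground energy remain the lowest. They satisfy $\lambda_i'(s)=\langle\psi_i(s),V\psi_i(s)\rangle$.

Apply Step 3 to each term of $V$ on a cube of side at most $L^*/4$. The remaining terms have total norm at most $CJL^De^{-\mu L^*/4}$. Hence $|\lambda_i'(s)-\lambda_j'(s)|\le CJL^De^{-cL^*}$ for any two of these branches. Integrating over $s\in[0,1]$ proves the theorem. ∎

## 7. Proofs of Proposition 3 and Corollary 4

**Proposition 3, part 1.** We first recall Corollary 1 of [1]. Let $O$ act on a cube $\Gamma$ such that $b_2(\Gamma)$ has side at most $L^*$. The operator $P(b_1(\Gamma))\,(O-\omega(O))\,P(b_1(\Gamma))$ commutes with all checks, so it annihilates $P$ by TQO-1. Then TQO-2 gives
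$$P(b_2(\Gamma))\,O\,P(b_2(\Gamma))=\omega(O)P(b_2(\Gamma)).\tag{18}$$

Use the $\ell^\infty$ metric and $r(k)=7k$. Balls of this radius have at most $15^Dk^D$ sites.

Let $|X|=k\le L^*/7$. Start with the $k$ cubes of side 7 centred at the points of $X$. Whenever two cubes intersect, replace them by a cube that contains both and whose side is at most the sum of their sides. The process ends with disjoint cubes of total side at most $7k\le L^*$. Write these as $b_2(\Gamma_i)$.

The union of the $\Gamma_i$ contains the 1-neighbourhood of $X$. So every $O\in\mathcal B_X$ is a linear combination of tensor products of operators on the $\Gamma_i$. By (18), the projection $P'=\prod_iP(b_2(\Gamma_i))$ satisfies $P'OP'\in\mathbb CP'$. Each of the cubes lies within distance $7k$ of $X$, so $\hat P_X\le P'$. This proves (TQO).

**Part 2.** Use the graph metric in which two qubits are adjacent if they share a check. Let $|X|=k\le d$, and expand $O\in\mathcal B_X$ in Pauli operators on the 1-neighbourhood of $X$. Each has weight at most $w^2k<d_c$.

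If $r(k)\ge1$, a Pauli operator that anticommutes with a generator vanishes when compressed by $\hat P_X$. Any other is a multiple of a stabilizer. Write that stabilizer as a product of as few generators as possible, hence at most $K_0w^2k$. Let $f_j$ count those at distance at least $j$ from $X$.

For $j\ge2$, the product of these $f_j$ generators acts nontrivially only on qubits shared with one of the remaining generators. Those qubits are at distance exactly $j$ from $X$. So this product has weight at most $w(f_j-f_{j+1})<d_c$. Minimality now gives
$$f_j\le K_0w(f_j-f_{j+1}).$$
Thus $f_j$ decays geometrically, and vanishes for $j>r(k):=C\log(2k)$ with $C=C(w,K_0)$. The stabilizer therefore acts as the identity on the range of $\hat P_X$. Finally, a ball of radius $r(k)$ has at most $w^{2r(k)}\le Kk^m$ sites. ∎

**Corollary 4.** Part 1 is Theorem 1(a) combined with Proposition 3.

For part 2, define $\kappa_\infty$ by $\varepsilon e^{(\kappa_\infty+w+1)k}=J_0$, and take $\varepsilon_0$ small enough that $\kappa_\infty\ge1$. Theorem 1(b) gives $b\le1/4$ and
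$$\delta\le CL^De^{-\kappa_\infty L^*/7}\le CL^D(C\varepsilon)^{L^*/(7k)}.$$
For large $L$ we have $\delta\le1/8$, so the gap is at least $1-b-2\delta\ge1/2$.

For part 3, note that the perturbations of [1] satisfy $\max_x\sum_{X\ni x}|X|^p\|V_X\|\le C_pJ$ for every $p$. Fix $p$ as in part 1. For small $J$ and large $L$, part 1 applies to each $sV$ with $0\le s\le1$, and gives $\delta\le J$ and a gap of at least $1/2$.

Theorem 2 then bounds the width of the lowest band by $CJL^De^{-cL^*}$. Since $L^*\ge L^\theta$, the factor $L^D$ can be absorbed by decreasing $c$. Move the energy origin to the ground energy, which changes the shift by at most $J$. Every eigenvalue outside the lowest band then lies within $(b+2J)j$ of some $j\ge1$ in $\operatorname{spec}H_0$. This proves the claim for large $L$. For bounded $L$ it follows from $\|V\|\le CJ$. ∎

## 8. Sharpness

**Theorem 1(a) fails for every $p<1$.** Take the toric code with $L\geq4k$. Let $V$ be $(2k^2)^{-1}$ times the sum of the Wilson loops around all $k\times k$ squares. Each loop has $4k$ edges, and each edge lies on $2k$ loops. The norm in (a) is therefore $4^pk^{p-1}$, which tends to 0 as $k\to\infty$.

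The perturbation commutes with $H_0$, and the code space is an eigenspace of $H_0+sV$. Two distant fluxes change the sign of $2k^2$ loops. Their energy relative to the code space is $2-2s$. So the gap above the four lowest levels closes for some $s\le1$.

The optimal exponent for the toric code thus lies between 1 and 16. Determining it remains open.

**The condition $\alpha>D$ is necessary.** Take qubits with $n_x=|1\rangle\langle1|_x$, and let
$$H_0=\sum_xn_x,\qquad V=-\varepsilon\sum_{x\ne y}|x-y|^{-\alpha}n_xn_y .$$
The fully occupied state crosses the vacuum at $\varepsilon=\big(\sum_{y\neq0}|y|^{-\alpha}\big)^{-1}$. If $\alpha\le D$, this tends to 0 as $L\to\infty$.

**The splitting can be as large as $e^{-O(L^*)}$.** In the toric code, where $L^*$ is proportional to $L$, add the field $-\varepsilon\sum_e\sigma^z_e$ along one straight noncontractible cycle. Let $\psi$ be a ground state that is an eigenvector of the logical operator crossing this cycle.

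The vectors $\prod_{e\in S}\sigma^z_e\,\psi$, with $S$ a subset of the cycle, are orthonormal and span an invariant subspace. On it, the Hamiltonian counts the endpoints of $S$ and flips single edges with amplitude $-\varepsilon$. This is the transverse-field Ising ring. For $0<\varepsilon<1/2$, its exact solution gives the splitting $(2\varepsilon)^{L+o(L)}$ [17]. So the exponents in parts 2 and 3 of Corollary 4 are optimal up to constant factors.
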